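\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\rth}{r^{\mbox{\scriptsize\rm th}}}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Twisted spin structures and Anosov flows]{Twisted spin structures
and\\Anosov flows on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The total space of an $r$-spin structure on a hyperbolic $2$-orbifold
carries an Anosov flow. We show that such a flow still exists when the
spin structure is twisted by a surface diffeomorphism, provided $r$ is
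large. For pseudo-Anosov twisting with all singularities at the
punctures no largeness is needed, and the hyperbolic $3$-manifolds so
obtained are exactly those with an oriented contact Anosov flow.
It follows that for every non-trivial fibred knot in a homology sphere,
$1/q$-surgery yields a manifold with an Anosov flow when $|q|$ is large,
and every surgery of small non-zero slope does so up to a cyclic cover.
For the figure-eight knot, the latter holds for all non-trivial surgeries.
\end{abstract}

\maketitle

\section{Introduction}
It is an old problem to decide which closed $3$-manifolds carry an
Anosov flow. For Seifert manifolds, the answer is a statement about spin
structures. Ghys~\cite{ghys84} and Barbot~\cite{barb96} proved that an
Anosov flow on such a manifold is orbit equivalent to a finite lift of
the geodesic flow of a hyperbolic orbifold~$\Sigma$. When everything is
orientable, the manifold is thus an $r$-spin structure, or $\rth$ root of
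the unit tangent bundle $ST\Sigma$: an $r$-fold covering that is
connected along the fibres. These roots were classified by Geiges and
Gonzalo~\cite{gego12}, who met them as the manifolds underlying taut
contact circles. Their existence is governed by arithmetic relations due
to Raymond and Vasquez~\cite{rava81}.

On hyperbolic manifolds, the standard source of Anosov flows is surgery
on a flow one already has~\cite{good83,frie83,foha13,boma22}. This applies
to special knots, and only to slopes at distance one from a
distinguished slope. A typical surgery on a hyperbolic fibred knot has a
{\em pseudo\/}-Anosov flow~\cite{frie83}, but the singular orbits of that
flow persist in all finite covers. It is an open question whether every
closed hyperbolic $3$-manifold has a finite cover with an Anosov flow,
see~\cite{potr25}.

We show here that the Seifert picture extends to the hyperbolic world.
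Remove suitable fibres from an $\rth$ root, and what remains is a product
$F\times S^1$. Replace this product by the mapping torus of a
diffeomorphism $f$ of~$F$, and fill the boundary according to the
Raymond--Vasquez relations. We call the result a {\em twisted root}.
It carries an Anosov flow as soon as $r$ is large in terms of~$f$
(Theorem~\ref{thm:root}). For pseudo-Anosov $f$ there is a version with
no largeness assumption. In the language of flows it reads as follows
(Theorem~\ref{thm:ample}): {\em if a pseudo-Anosov flow on a closed
oriented $3$-manifold has singular orbits $\gamma_j$ with $n_j\geq 3$
prongs, and a Birkhoff section whose boundary is a non-zero multiple of
$\sum_j(n_j-2)\gamma_j$, then an explicit finite cyclic cover carries an
Anosov flow.} The construction is exhaustive: it produces every hyperbolic
manifold that has a contact Anosov flow with orientable invariant bundles
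(Theorem~\ref{thm:class}).

For a fibred knot of genus $g\geq 1$ in a homology sphere, we deduce that
$p/q$-surgery carries an Anosov flow whenever $|p/q|$ is small and
non-zero and $(2g-1)|q|\equiv 1$ mod~$p$. Without the congruence, the same
is true of the $|p|$-fold cyclic cover (Theorem~\ref{thm:knot}). For these
slopes, taut foliations were constructed by Roberts~\cite{robe01}.
Congruences of this kind appear in Hu's study~\cite{hu23} of their Euler
classes.

Some of the tools are known. We recognise Anosov flows by a criterion of
Hozoori~\cite{hozo24}, which builds on the bi-contact structures of
Mitsumatsu~\cite{mits95} and Eliashberg--Thurston~\cite{elth98}. The
contact forms to which we apply it are of Thurston--Winkelnkemper
type~\cite{thwi75}. Reeb flows modelled on pseudo-Anosov maps and flows
occur in the work of Colin--Honda~\cite{coho13} and Zung~\cite{zung24}.
The passage from an Anosov flow to a transverse pseudo-Anosov flow, which
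our construction reverses, is due to Thurston~\cite{thur97}.

One consequence calls for a warning. We find Anosov flows on infinitely many
non-integral surgeries along the figure-eight knot, for instance that of
slope~$1/2$. This contradicts the non-existence statement for such
slopes in~\cite{yu23}. We have not located the source of the discrepancy,
so we end the paper with a second construction of some of these flows that
uses only classical surgery.

The material is arranged as follows. Section~\ref{section:framings}
produces Anosov flows from Reeb flows that rotate backwards relative to a
framing, and Section~\ref{section:filling} constructs such Reeb flows on
Dehn fillings. This is applied to general monodromies in
Section~\ref{section:roots} and to pseudo-Anosov ones in
Section~\ref{section:pA}. The converse is proved in
Section~\ref{section:converse}, and Section~\ref{section:knots} treats
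surgery on knots. The structure theory of Anosov flows is not used before
Section~\ref{section:converse}.

\section{Positive framings}
\label{section:framings}
Let $X$ be a nowhere zero vector field on a compact $3$-manifold~$M$,
tangent to the boundary, with flow~$\Phi_t$. Suppose that the normal bundle
$Q=TM/\R X$ is oriented. A {\em framing\/} is a nowhere zero section
$\nu$ of~$Q$. Choose a metric on~$Q$. For a non-zero $v\in Q$, let
$\Theta(t,v)$ be the total change, for $s\in[0,t]$, of the angle from
$D\Phi_s(v)$ to~$\nu$.

\begin{defn}
The framing $\nu$ is {\em positive\/} if $\Theta(t,v)\rightarrow+\infty$ as
$t\rightarrow\infty$, uniformly in~$v$.
\end{defn}

A change of metric or a homotopy of $\nu$ alters $\Theta$ by a bounded
amount, so neither affects positivity. Nor does a time change of the flow.
If $X$ is the Reeb field of a contact form~$\beta$, we identify $Q$ with
$\ker\beta$ and orient it by~$d\beta$. The example to keep in mind is
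$ST\Sigma$, with $\beta$ the connection form of a hyperbolic metric and
$\nu$ the tautological framing.

In the next two lemmas, $M$ is closed and $X$ is the Reeb field of~$\beta$.

\begin{lem}
\label{lem:average}
If there is a positive framing, then there is a smooth family $Y_c$,
$c\in\R$, of sections of\/ $\ker\beta$ with $Y_{c+\pi}=-Y_c$ and
$d\beta(Y_c,[X,Y_c])>0$.
\end{lem}

\begin{proof}
Complete the framing to an oriented frame $(\nu,\nu')$, and measure the
angle $\theta$ of a vector in this frame. The linearised flow, acting on
directions, lifts to a flow
\[ (x,\theta)\longmapsto\bigl(\Phi_t(x),G_t(x,\theta)\bigr) \]
on $M\times\R$, with $\p_\theta G_t>0$ and
$G_t(x,\theta+\pi)=G_t(x,\theta)+\pi$. By positivity there is a $T>0$ with
$G_T(x,\theta)<\theta$ everywhere. Set
\[ L(x,\theta)=\frac1T\int_0^TG_t(x,\theta)\,dt.\]
Then $\p_\theta L>0$ and $L(x,\theta+\pi)=L(x,\theta)+\pi$. So
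$\{L=c\}$ is the graph of a smooth function~$\theta_c$, and
$\theta_{c+\pi}=\theta_c+\pi$. Put
$Y_c=\cos\theta_c\,\nu+\sin\theta_c\,\nu'$.

The derivative of $L$ along the lifted flow is
$(G_T(x,\theta)-\theta)/T<0$. Hence the angle
$\theta_c(\Phi_t(x))-G_t(x,\theta_c(x))$, which vanishes at $t=0$, has
positive derivative there. The function
\[ d\beta\bigl(D\Phi_t(Y_c(x)),Y_c(\Phi_t(x))\bigr)=
   d\beta\bigl(Y_c(x),D\Phi_{-t}(Y_c(\Phi_t(x)))\bigr) \]
is a positive multiple of the sine of that angle, and its derivative at
$t=0$ is $d\beta(Y_c,[X,Y_c])$.
\end{proof}

We call an Anosov flow {\em oriented\/} if its stable and unstable line
bundles are orientable. The following is a form of Hozoori's
criterion~\cite{hozo24}; we include its short proof.

\begin{lem}
\label{lem:anosov}
A section $Y$ of\/ $\ker\beta$ with $d\beta(Y,[X,Y])>0$ generates an oriented
Anosov flow. Moreover, $\alpha=i_Yd\beta$ is a contact form, and it induces
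the orientation opposite to that of~$\beta$.
\end{lem}

\begin{proof}
The forms $\alpha,\beta$ span the annihilator of~$Y$, and $\alpha(X)=0$. Thus
\[ L_Y\beta=\alpha,\qquad L_Y\alpha=a\alpha+b\beta \]
for functions $a,b$, where
\[ b=d\alpha(Y,X)=\alpha([X,Y])=d\beta(Y,[X,Y])>0.\]
If $Y'\in\ker\beta$ satisfies $d\beta(Y,Y')=1$, then on $(X,Y,Y')$ the forms
$\beta\wedge d\beta$ and $\alpha\wedge d\alpha$ take the values $1$
and~$-b$. This proves the second statement.

For a vector transported by the flow of~$Y$, the values $x$ of $\beta$ and
$y$ of $\alpha$ satisfy $\dot x=y$ and $\dot y=bx+ay$. The slope $z=y/x$
therefore obeys
\[ \dot z=b+az-z^2,\qquad \dot x=zx.\]
For small $\ve>0$ we have $\dot z>0$ at $z=\pm\ve$ and $\dot z<0$ at
$z=\pm1/\ve$, all over~$M$. So the cone $\{\ve\leq z\leq1/\ve\}$ in $TM/\R Y$
is strictly invariant and exponentially expanded in forward time. The same
holds for $\{-1/\ve\leq z\leq-\ve\}$ in backward time. By the cone criterion,
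$TM/\R Y$ splits into an expanded and a contracted invariant line bundle.
Both are oriented by~$\beta$.

These bundles lift to $TM$ in the usual way. For a vector over the
contracted line, the $Y$-component has exponentially small derivative
and hence a limit as $t\rightarrow\infty$; the vectors with limit zero form
the stable bundle. Reversing time gives the unstable bundle.
\end{proof}

\section{Dehn filling}
\label{section:filling}
A {\em block\/} is a compact $3$-manifold $N$ with a closed $1$-form $u$ and
a closed $2$-form $\Omega$ such that $u\wedge\Omega$ is nowhere zero. We
require each boundary component to have a collar
$[I_0,I_0+\ve)\times\R^2/\Lambda$, where $\Lambda$ is a lattice, with
coordinates $(I,\vp,t)$ in which
\[ u=dt,\qquad\Omega=dI\wedge d\vp.\]
Define $X$ by $i_X\Omega=0$ and $u(X)=1$, so that $X=\p_t$ on the collars.
Orient $Q\cong\ker u$ by~$\Omega$.

After a homotopy, a framing $\nu$ is given on each collar by
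$\cos\psi\,\p_I+\sin\psi\,\p_\vp$, where $\psi$ is a linear function of
$(\vp,t)$ with $\psi(\Lambda)\subset2\pi\Z$. If $\nu$ is positive, then
$\p_t\psi>0$.

Let $m\in\Lambda$ be primitive with $\vp(m)>0$, and let $A>-I_0$. Prolong
the collar down to $I=-A$, and collapse the circles of direction $m$ in
the torus $\{I=-A\}$. This attaches a solid torus $V_A$ with meridian~$m$.

\begin{lem}
\label{lem:torus}
The form $(I+A)\,d\vp$ is smooth on~$V_A$, and so is every constant linear
combination of $d\vp$ and $dt$ that vanishes on~$m$. Both $\Omega$ and $X$
extend over $V_A$ without zeros. If $\psi(m)=-2\pi$, then $\nu$ extends over
$V_A$ so as to turn at the constant rate $\p_t\psi$ relative to the linearised
flow, which is isometric there.
\end{lem}

\begin{proof}
Complete $m$ to a basis $(m,l)$ of~$\Lambda$. Let $\vartheta,s$ be the linear
functions with $\vartheta(m)=s(l)=2\pi$ and $\vartheta(l)=s(m)=0$, and put
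$\rho=\sqrt{I+A}$. We take $(\rho,\vartheta,s)$ as cylindrical coordinates
on~$V_A$. Write $\vp=a\vartheta+bs$, where $a>0$. Then
$(I+A)\,d\vp=\rho^2(a\,d\vartheta+b\,ds)$ is smooth, and its differential
$\Omega$ has no zeros. A constant form vanishing on $m$ is a multiple
of~$ds$. The field $X$ is a constant combination of $\p_\vartheta$
and~$\p_s$, with non-zero $\p_s$-component since $d\vp(X)=0$.

Identify $Q$ with the bundle tangent to the meridional discs. Modulo~$X$, the
vectors $\p_I$ and $\p_\vp$ are positive multiples of $\p_\rho$
and~$\p_\vartheta$. Choose a metric on $Q$ that is invariant under
translations in $\vartheta$ and~$s$, makes these vectors orthogonal, matches
$dI^2+d\vp^2$ on the collar, and is Euclidean near the core. Let $\nu$ be the
unit vector at angle $\psi$ from~$\p_\rho$. Near the core, its angle with a
constant direction in the disc is $\psi+\vartheta$. This linear function
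vanishes on~$m$, so it depends on $s$ only, and $\nu$ is smooth.
\end{proof}

\begin{prop}
\label{prop:fill}
Let $N$ be a block with $\Omega$ exact and with a positive framing. Let $M$
be obtained by filling each boundary torus along a primitive class $m$ with
\begin{equation}
\label{eqn:fill}
\vp(m)>0,\qquad t(m)>0,\qquad\psi(m)=-2\pi.
\end{equation}
Then $M$ carries an oriented Anosov flow that is homotopic to its reverse
through Anosov flows.
\end{prop}

\begin{proof}
Write $\Omega=d\eta$. After subtracting an exact form, we have
$\eta=I\,d\vp+\sigma$ near each boundary torus, where $\sigma$ is a constant
combination of $d\vp$ and~$dt$. For a large constant $C$ the form
$\beta=\eta+Cu$ is positive on~$X$, both on $N$ and on the prolonged collars.
Since $t(m)>0$, we may also assume that
\[ A:=\frac{\sigma(m)+Ct(m)}{\vp(m)}>-I_0 \]
at each boundary torus. Attach~$V_A$. There we have
\[ \beta=(I+A)\,d\vp+(\sigma+C\,dt-A\,d\vp), \]
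and the last bracket vanishes on~$m$. By Lemma~\ref{lem:torus}, $\beta$ is a
contact form on $M$ with $d\beta=\Omega$ and Reeb field $X/\beta(X)$. The
framing extends, and it is positive on each of the invariant pieces $N$
and~$V_A$. Now apply Lemmas \ref{lem:average} and~\ref{lem:anosov}.
\end{proof}

\section{Twisted roots}
\label{section:roots}
Let $F$ be a compact, connected, oriented surface with non-empty boundary, and
$f$ a diffeomorphism of $F$ equal to the identity near~$\p F$. Write
\[ N_f=F\times\R/(x,t+1)\sim(f(x),t) \]
for the mapping torus. We assume that the bundle tangent to its fibres is
trivial, and fix a nowhere zero section~$\nu_0$.

Near each boundary circle of $F$ choose oriented coordinates
$(I,\vp)\in[-1,-1+\ve)\times\R/2\pi\Z$. The lattice of the corresponding
boundary torus of $N_f$ is spanned by $\lambda_j=(2\pi,0)$ and
$\mu_j=(0,1)$. The angle function of $\nu_0$ has the form
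\[ -w_j\vp+2\pi c_jt,\qquad w_j,c_j\in\Z.\]
If we cap off the boundary circle with a disc, $\nu_0$ has index $1-w_j$ on
that disc. Hence $\sum_jw_j=-\chi(F)$.

\begin{defn}
An {\em $\rth$ root twisted by $f$} is a Dehn filling of $N_f$ along classes
$p_j\mu_j+q_j\lambda_j$, with $p_j,q_j>0$, such that
\begin{equation}
\label{eqn:rava}
(r+c_j)p_j=w_jq_j-1\quad\mbox{for all $j$}.
\end{equation}
\end{defn}

\begin{rem}
Suppose that $f$ is the identity and $\nu_0$ is independent of~$t$. Then
$(x,t)\mapsto e^{2\pi irt}\nu_0(x)$ is a fibrewise $r$-fold covering of the
unit tangent bundle of~$F$. Equation (\ref{eqn:rava}) says that it extends to
an $\rth$ root of $ST\Sigma$, where $\Sigma$ is $F$ capped off with cone
points of order~$q_j$. So (\ref{eqn:rava}) is the Raymond--Vasquez relation
of \cite[Section~4]{gego12}, in unnormalised Seifert invariants.
\end{rem}

For a power $f^d$ we use the lift of $\nu_0$ to the $d$-fold cyclic cover
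$N_{f^d}$ of~$N_f$. Recall from~\cite{gego95} that a {\em contact circle\/} is
a pair of $1$-forms all of whose non-trivial linear combinations are contact
forms.

\begin{thm}
\label{thm:root}
There is a number $r_0>0$, depending only on $f$ and~$\nu_0$, with the
following property. For $d\geq1$ and $r\geq dr_0$, every $\rth$ root twisted
by $f^d$ carries an oriented Anosov flow, homotopic to its reverse through
Anosov flows. It also carries a contact circle of tight contact forms.
\end{thm}

\begin{proof}
The $1$-forms on $F$ that equal $I\,d\vp$ near $\p F$ and have positive
differential form a non-empty convex set, invariant under~$f$. As
in~\cite{thwi75}, interpolation yields a $1$-form $\eta$ on $N_f$ that equals
$I\,d\vp$ near the boundary, with $d\eta$ positive on each fibre. Thus
$(N_f,dt,d\eta)$ is a block with exact $2$-form.

Choose a metric on $Q$ equal to $dI^2+d\vp^2$ on the collars. By compactness,
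there is an $r_0$ such that the linearised flow turns every direction,
relative to~$\nu_0$, with angular speed less than~$2\pi r_0$. Lift all these
data to $N_{f^d}$, where $t\in\R/d\Z$, and put
\[ \nu=e^{2\pi irt/d}\nu_0.\]
For $r\geq dr_0$ this framing turns faster than the linearised flow, at every
point and in every direction. In particular, it is positive. Its angle
function is $\psi=-w_j\vp+2\pi(c_j+r/d)t$, and the filling class is
$m=(2\pi q_j,dp_j)$. For $f^d$ the constant $c_j$ in (\ref{eqn:rava}) becomes
$dc_j$, so that equation says $\psi(m)=-2\pi$. Hence
Proposition~\ref{prop:fill} applies.

By Lemma~\ref{lem:torus}, the pointwise inequality persists on the solid
tori. So every $Y=e^{ic}\nu$, $c\in\R$, regarded as a section of
$\ker\beta$, satisfies the hypothesis of Lemma~\ref{lem:anosov}. The forms
$\alpha=i_Yd\beta$ therefore constitute a contact circle. Each pair
$(\ker\alpha,\ker\beta)$ is a bi-contact structure of an Anosov flow, and such
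contact structures are tight~\cite{mits95,elth98}.
\end{proof}

\section{Pseudo-Anosov monodromy}
\label{section:pA}
Now let $f$ be an orientation preserving pseudo-Anosov map of a closed,
connected, oriented surface~$S$, relative to a finite non-empty invariant set
$P$ that {\em contains all the singularities}. In natural coordinates $(x,y)$,
the derivative of $f$ is $\pm\mbox{\rm diag}(e^\ell,e^{-\ell})$ with $\ell>0$.
The mapping torus $N^\circ$ of $f$ on $S\setminus P$ carries the forms
$u=dt$ and $\Omega=dx\wedge dy$, the suspension flow, and the fibre metric
$e^{2\ell t}dx^2+e^{-2\ell t}dy^2$.

Near a puncture we introduce polar coordinates by
\[ e^{\ell t}x+ie^{-\ell t}y=\sqrt{2I}\,e^{i\vp}.\]
This identifies each end of $N^\circ$ with $(0,\ve)\times\R^2/\Lambda_j$,
where $\vp(\Lambda_j)\subset\pi\Z$. A direct computation gives
\begin{equation}
\label{eqn:omega}
\Omega=dI\wedge d\vp+d\bigl(h(I)\sin2\vp\bigr)\wedge dt,\qquad h(I)=\ell I.
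\end{equation}

Let $M$ be the Dehn filling along primitive classes $m_j\in\Lambda_j$, and
write
\[ \vp(m_j)=n_j\pi,\qquad t(m_j)=p_j,\]
with the sign of $m_j$ chosen so that $n_j\geq0$. If all $n_j\geq 2$, the
suspension flow induces a pseudo-Anosov flow on $M$ in which the cores
$\gamma_j$ have $n_j$ prongs~\cite{frie83}. The fibre becomes a Birkhoff
section with boundary $\pm\sum_jp_j\gamma_j$.

\begin{defn}
The filling is {\em ample\/} if all $n_j\geq3$ and there is a rational
number $\kappa$ with
\begin{equation}
\label{eqn:ample}
\kappa p_j=n_j-2\quad\mbox{for all $j$}.
\end{equation}
\end{defn}

Reversing the orientation of $S$ changes the signs of the $p_j$, so we may
assume that $\kappa$ and the $p_j$ are positive. On the universal cover
of~$N^\circ$, let $\nu^\circ$ be the unit vector field tangent to the fibres
at angle $\pi\kappa t$ from~$\p_x$. Its monodromy is the character
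\[ \zeta(\gamma)=\pm e^{\pi i\kappa u(\gamma)},\qquad\gamma\in\pi_1(N^\circ),\]
where the sign records whether $\gamma$ preserves the orientation of the
$x$-direction. On the ends, the angle from $\p_I$ to $\nu^\circ$ is
\[ \psi=\pi\kappa t-\vp,\]
so (\ref{eqn:ample}) says precisely that $\psi(m_j)=-2\pi$. In particular
$\zeta(m_j)=1$, and $\zeta$ defines a finite cyclic cover $M_\zeta$ of~$M$.
If $\zeta$ is trivial, we call $M$ a {\em pseudo-Anosov root}.

The form $\Omega$ need not be exact. We shall repair this by inserting area
along some closed orbits, and the next lemma provides enough of them. Write
$N$ for the compact manifold with interior~$N^\circ$.

\begin{lem}
\label{lem:span}
There are finitely many closed orbits $\gamma$ in $N^\circ$ such that the
intersection numbers $Z\mapsto Z\cdot\gamma$ positively span the dual of
$H_2(N;\R)/H_2(\p N;\R)$.
\end{lem}

\begin{proof}
Otherwise, by duality, there is a non-zero class $v\in H^1(N;\R)$ that
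vanishes on $\p N$ and is non-negative on all closed orbits. By
Fried~\cite{frie79,frie82}, such a class lies in the closure of the cone
spanned by the classes of cross-sections. The Thurston norm of a cross-section
is minus its Euler characteristic~\cite{thur86}. The stable foliation has no
interior singularities, so this equals half the number of prongs on the
boundary, which is a linear function of the restriction of the class
to~$\p N$. Hence $v$ has norm zero. This is impossible, because $N^\circ$ is
hyperbolic.
\end{proof}

For the exterior of a knot in a rational homology sphere the quotient is zero,
and no orbits are needed.

\begin{thm}
\label{thm:ample}
If $M$ is an ample filling, then $M_\zeta$ carries an oriented Anosov flow,
homotopic to its reverse through Anosov flows.
\end{thm}

\begin{proof}
Remove from $N^\circ$ the orbits of Lemma~\ref{lem:span}. We call the new ends
{\em auxiliary}. They too are described by~(\ref{eqn:omega}), and their
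meridians satisfy $\vp(m)=2\pi$, $t(m)=0$ and $\psi(m)=-2\pi$.

Fix $0<\delta<\kappa/2$. Prolong every end to $I\geq-3$, and extend $h$
smoothly so that
\begin{itemize}
\item $h=0$ near $I=-3$, and $h'\leq0$ on $[-3,-2]$;
\item $h=-\delta$ on $[-2,-1]$;
\item $h'\geq0$ on $[-1,0]$.
\end{itemize}
Formula (\ref{eqn:omega}) then defines a block~$N'$. On the ends, its flow is
given by
\begin{equation}
\label{eqn:flow}
\dot I=2h(I)\cos2\vp,\qquad\dot\vp=-h'(I)\sin2\vp,\qquad\dot t=1.
\end{equation}
The tori $\{I=0\}$ are invariant, and on the original part of $N'$ we still
have the suspension flow.

Choose a smooth fibre metric on $N'$ that agrees with the original one away
from the ends and keeps $\p_I$ and $\p_\vp$ orthogonal on the ends. On the
cover of $N'$ defined by~$\zeta$, let $\nu$ equal $\nu^\circ$ away from the
ends, and let it make the angle $\psi$ with $\p_I$, in the new metric, on the
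ends. We claim that $\nu$ is positive.

On the original part, the linearised flow preserves the $x$- and
$y$-directions. So for $\nu^\circ$ we have $\Theta=\pi\kappa t+O(1)$. Where
$\nu$ and $\nu^\circ$ differ, they lie in the same quadrant of the frame
$(\p_I,\p_\vp)$. The same estimate therefore holds for~$\nu$.

On $\{-3\leq I\leq0\}$, each orbit keeps $\vp$ in an interval between
consecutive multiples of~$\pi/2$. Hence $\psi$ grows like $\pi\kappa t+O(1)$,
and we must bound the turning of the linearised flow in the frame
$(\p_I,\p_\vp)$. The first two equations in (\ref{eqn:flow}) form an
autonomous planar system, so the linearised flow transports the velocity
$(\dot I,\dot\vp)$. Suppose this is non-zero. While the orbit stays in
$\{I\leq-1\}$, or while it stays in $\{I\geq-2\}$, the component $\dot\vp$
does not change sign, so the velocity turns by at most~$\pi$. Crossing the
strip $\{-2\leq I\leq-1\}$ takes time at least $1/(2\delta)$. In time $t$ the
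velocity thus turns by at most $2\pi\delta t+2\pi$. Any other vector turns by
the same amount up to an error of~$\pi$. By continuity this bound holds on the
closure of the set of non-stationary points, and elsewhere the linearised flow
is trivial. We conclude that
\[ \Theta\geq\pi(\kappa-2\delta)t-O(1),\]
which proves the claim.

Next, fill the auxiliary boundary torus around each orbit $\gamma$ with a
solid torus~$V_{A_\gamma}$, where $A_\gamma>3$. Since $t(m)=0$, the form $u$
extends by Lemma~\ref{lem:torus}, and we obtain a block diffeomorphic to~$N$.
The same lemma extends $\nu$ to a positive framing on its $\zeta$-cover. For a
closed oriented surface $Z$ in $N$ we have
\[ \int_Z\Omega=c(Z)+2\pi\sum_\gamma A_\gamma\,Z\cdot\gamma,\]
where the functional $c$ is independent of the $A_\gamma$ and vanishes on
$H_2(\p N;\R)$. By Lemma~\ref{lem:span}, the right-hand side can be made to
vanish identically with positive~$A_\gamma$. Adding a large multiple of a
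positive relation between the $\gamma$ ensures $A_\gamma>3$. Now $\Omega$ is
exact.

On the $\zeta$-cover of this block, the lifts of the $m_j$
satisfy~(\ref{eqn:fill}). Proposition~\ref{prop:fill} completes the proof.
\end{proof}

\section{Contact Anosov flows on hyperbolic manifolds}
\label{section:converse}
A {\em contact\/} Anosov flow is an Anosov Reeb flow. An Anosov flow is
{\em $\R$-covered\/} if its weak stable foliation, lifted to the universal
cover, has leaf space~$\R$. Such a flow is either orbit equivalent to a
suspension or of the type called {\em skew\/}~\cite{barb95}. Contact Anosov
flows are skew by Barbot~\cite{barb01}, and skew flows are orbit equivalent to
contact Anosov flows by Marty~\cite{mart23}.

\begin{lem}
\label{lem:contact}
An Anosov flow on a closed oriented hyperbolic $3$-manifold that is homotopic
to its reverse through Anosov flows is orbit equivalent to a contact Anosov
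flow.
\end{lem}

\begin{proof}
By structural stability, every closed orbit is freely homotopic to the reverse
of a closed orbit. The flow is transitive because the manifold is
atoroidal~\cite{brun93}. Barthelm\'e, Frankel and Mann
\cite[Section~2]{bfm25} show that a transitive Anosov flow that is not
$\R$-covered has closed orbits that are not corners of lozenges, and hence not
freely homotopic to the reverse of any closed orbit. So our flow is
$\R$-covered. A hyperbolic manifold carries no suspension Anosov flow, so the
flow is skew.
\end{proof}

For the converse, let $M$ be a closed hyperbolic $3$-manifold with an
oriented contact Anosov flow and weak stable foliation~$\calF$. Put
$\Gamma=\pi_1(M)$. We use the following results of
Thurston~\cite{thur97}, Calegari~\cite{cale00} and Fenley~\cite{fenl02}; see
also the account in~\cite{bffp24}.
\begin{itemize}
\item[(a)] In a suitable coordinate $s$ on the leaf space $\R$ of
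$\widetilde\calF$, the group $\Gamma$ acts by increasing homeomorphisms that
commute with $s\mapsto s+1$.
\item[(b)] There is a pseudo-Anosov flow $\Phi$ transverse to $\calF$ each of
whose lifted orbits crosses every leaf of $\widetilde\calF$, in the direction
of increasing~$s$. The orbit space $\calO$ of the lifted flow is thus
identified with any one leaf.
\item[(c)] The circle at infinity of the leaf compactifies $\calO$ to a disc on
which $\Gamma$ acts, and the action on the boundary is that on $\R/\Z$ given
by~(a). The stable leaves of $\Phi$ in $\calO$ are quasi-geodesic. In
particular, a non-singular leaf has two distinct endpoints, and the prongs of
a singular leaf have distinct endpoints.
\end{itemize}
Orient $\calO$ so that $\R/\Z$ is its oriented boundary. Let $N$ be obtained
from $M$ by blowing up the singular orbits of $\Phi$ into boundary tori. Let
$n_j\geq 3$ be their numbers of prongs, and $m_j$ their meridians, oriented
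positively in~$\calO$.

\begin{prop}
\label{prop:class}
There is a class $w\in H^1(N;\Z)$, dual to a cross-section of the flow on~$N$,
with $w(m_j)=n_j-2$. Its reduction mod~$2$ is the obstruction to co-orienting
the stable foliation of\/~$\Phi$.
\end{prop}

\begin{proof}
Let $U\subset\calO$ be a non-singular stable leaf. The lifts of its endpoints
cut $\R$ into a sequence of intervals, which belong alternately to the two
sides of~$U$. Let $E_U$ be the set of these intervals, and $\tau$ the map that
sends each interval to the next. Thus $\tau^2$ is translation by~$1$.

If $U$ and $U'$ cross a common product rectangle of~$\calO$, their
corresponding sides are nested. This gives an order preserving bijection
$E_U\rightarrow E_{U'}$. These bijections are compatible with one another, and
so they define a $\Gamma$-equivariant principal $\Z$-bundle $E$ over the
regular part of~$\calO$. Given a loop in the interior of~$N$, lift it to a
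path in $\widetilde M$ from some point to its image under $g\in\Gamma$. Let $a$
be an element of $E$ over the initial point, and $a'$ its parallel transport
along the path. Define the value of $w$ on the loop by
\[ g(a)=\tau^w(a').\]
This is a cohomology class. Since $\tau$ exchanges the sides of a leaf, its
reduction mod~$2$ is as claimed.

Consider a singular point of $\calO$ with $n$ prongs. Let $(\xi_i)_{i\in\Z}$
be the increasing sequence of lifts of their endpoints, so that
$\xi_{i+n}=\xi_i+1$. A nearby leaf in the sector between prongs $i$ and $i+1$
determines an interval $a_i\subset[\xi_i,\xi_{i+1}]$, which belongs to the side
facing away from the singular point. The next interval $\tau(a_i)$
contains~$a_{i+1}$. Parallel transport across prong $i+1$ therefore takes
$\tau(a_i)$ to~$a_{i+1}$. After a full turn, $\tau^n(a_0)$ has become
$a_n=\tau^2(a_0)$. Hence $w(m_j)=n_j-2$.

Finally, the time a lifted orbit takes to pass from leaf $s$ to leaf $s+1$ is
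a continuous $\Gamma$-invariant function of the starting point, so it is
bounded. Take an orbit segment in $N$ of duration $T$ whose endpoints are close,
and close it up by a short path. The corresponding $g\in\Gamma$ moves one point
of~$\R$, and hence by (a) every point, forward by at least $cT-O(1)$, for a
fixed $c>0$. Parallel transport in $E$ is trivial along the orbit, and along
the short path it moves intervals by a bounded distance. So $w\geq 2cT-O(1)$ on
this loop. Thus $w$ is positive on all homology directions of the flow, and it
is dual to a cross-section by the Schwartzman--Fried
criterion~\cite{frie82}.
\end{proof}

Write $w=\kappa u$ with $u$ primitive and $\kappa$ a positive integer. The
return map of a cross-section dual to $u$ is pseudo-Anosov~\cite{frie83}, with
no singularities away from the punctures. The proposition says that
(\ref{eqn:ample}) holds and that $\zeta$ is trivial. Together with
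Theorem~\ref{thm:ample} and Lemma~\ref{lem:contact}, this gives the hyperbolic
counterpart of the Seifert classification.

\begin{thm}
\label{thm:class}
A closed hyperbolic $3$-manifold carries an oriented contact Anosov flow if
and only if it is a pseudo-Anosov root.\hfill\qed
\end{thm}

\section{Surgery along fibred knots}
\label{section:knots}
Let $K$ be a fibred knot of genus $g\geq1$ in a closed oriented $3$-manifold.
Write $K(p/q)$ for the result of $p/q$-surgery, with $p,q$ coprime and $q>0$.
We assume that the bundle tangent to the fibres of the exterior is trivial. In
an integral homology sphere this is automatic, since the exterior has no second
cohomology.

\begin{thm}
\label{thm:knot}
There is an $\ve>0$ such that the following holds for $0<|p/q|<\ve$.
\begin{itemize}
\item[(i)] If $(2g-1)q\equiv1$ {\rm mod}~$p$, and in particular if $p=\pm1$,
then $K(p/q)$ carries an Anosov flow.
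\item[(ii)] In all cases, a $|p|$-fold cyclic cover of $K(p/q)$ carries an
Anosov flow.
\end{itemize}
The manifolds with these flows also carry contact circles of tight contact
forms. If $K$ is hyperbolic, they are hyperbolic, and the flows can be taken to
be contact.
\end{thm}

\begin{proof}
Write the exterior as $N_f$, with $\mu_1$ the meridian of~$K$. Then $w_1=2g-1$,
and we can choose $\nu_0$ with $c_1=0$. Reversing the orientation of the fibre
replaces $\lambda_1$ by $-\lambda_1$, so it suffices to treat the filling along
$p\mu_1+q\lambda_1$ with $p>0$. For $p/q$ small we have
$(w_1q-1)/p\geq r_0$.

In case~(i), the filling is a root twisted by $f$ with $r=(w_1q-1)/p$. In
general, the covering $N_{f^p}\rightarrow N_f$ extends over the solid torus.
The lifted filling class is $\mu_1+q\lambda_1$ in the basis of~$N_{f^p}$, so
the cover is a root twisted by $f^p$ with $r=w_1q-1\geq pr_0$. In both cases
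Theorem~\ref{thm:root} applies. If $K$ is hyperbolic, decrease $\ve$ so as to
avoid the finitely many exceptional slopes, and use Lemma~\ref{lem:contact}.
\end{proof}

By contrast, no closed hyperbolic manifold carries a {\em taut\/} contact
circle~\cite{gego95}.

\begin{cor}
Every closed, connected, orientable $3$-manifold contains a null-homologous
knot $K$ such that, for all large~$q$, the manifolds $K(\pm1/q)$ are hyperbolic
and carry contact Anosov flows.
\end{cor}

\begin{proof}
By the Lutz--Martinet theorem there is a contact structure that is trivial as a
plane bundle. It is supported by an open book with connected binding $K$ and
pseudo-Anosov monodromy~\cite{coho08}. On the exterior of~$K$, the contact
planes and the pages are both transverse to a Reeb field. So the bundle tangent
to the pages is trivial, and Theorem~\ref{thm:knot} applies.
\end{proof}

If the monodromy is pseudo-Anosov without interior singularities, the slope
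need not be small. With a single end, equation (\ref{eqn:ample}) merely
defines~$\kappa$, so every filling with $n_1\geq3$ and $p_1\neq0$ is ample.

Take, for example, a once-punctured torus bundle whose monodromy has trace
greater than~$2$. Its lattice is spanned by the boundary $(2\pi,0)$ of the
fibre and the degeneracy class $(0,1)$. For the figure-eight knot, the latter
is the meridian. Write $M(p/q)$ for the filling along $(2\pi q,p)$. For $q=1$
it carries an Anosov flow by~\cite{good83,frie83}. For $q\geq2$ we have
$p\neq 0$ and $n_1=2q$, so the filling is ample, with
$\zeta=e^{2\pi i(q-1)u/p}$. Theorem~\ref{thm:ample} now gives the following.

\begin{thm}
\label{thm:torus}
For all coprime $p,q$ with $q\geq2$, the manifold $M(p/q)$ has a cyclic cover
of degree $|p|/\gcd(p,q-1)$ that carries an Anosov flow.

In particular, every non-trivial surgery along the figure-eight knot has a
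finite cyclic cover with an Anosov flow, and $p/q$-surgery itself carries one
whenever $q\equiv1$ {\rm mod}~$p$.\hfill\qed
\end{thm}

\begin{rem}
In view of~\cite{yu23}, we check the slopes $\pm(q-1)/q$, $q\geq 2$, by a
different route. Let $\Sigma$ be a hyperbolic torus with one cone point of
order~$q$, and $F$ the complement of a small disc around that point. With
respect to the flat framing of the torus, $ST\Sigma$ is the filling of
$F\times S^1$ along $(q-1)\mu_1+q\lambda_1$.

Let $a,b$ be simple closed geodesics in $F$ that meet once. They have winding
number zero, so their tangential lifts are isotopic to copies of $a$ and $b$ on
two different pages $F\times\{t\}$. The lifts are closed orbits of the geodesic
flow. The circle fibres are transverse both to the pages and to the weak stable
foliation, so the stable framing of these orbits is the page framing.
Goodman--Fried surgery on them~\cite{good83,frie83} therefore inserts Dehn
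twists along $a$ and $b$ into the monodromy, with any exponents we like, and it
yields an Anosov flow.

For the exponents $(1,-1)$, the product $F\times S^1$ turns into the exterior
of the figure-eight knot, with meridian~$\mu_1$. This knot is amphichiral, so
both surgeries of slope $\pm(q-1)/q$ carry Anosov flows. For the exponents
$\pm(1,1)$ we obtain surgeries along trefoils. These are Seifert fibred over
the spheres with cone orders $(2,3,5q+1)$ and $(2,3,7q-1)$, and they are fifth
and seventh roots of the unit tangent bundle, in agreement
with~\cite{barb96,gego12}.
\end{rem}

\end{document}
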